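\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\proof}{\noindent{\em Proof}. }
\newcommand{\qed}{\ $\Box$\medskip}

\begin{document}

\title{On the drift of a massive piston at all times\\ and without a velocity cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a piston of mass $M$ between two infinite ideal gases with equal
pressures and different temperatures. Kinetic theory predicts that it drifts
toward the hotter gas at a speed of order $1/M$. Chernov proved this on time
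intervals of polynomial length in $M$, for gases with no slow and no fast
atoms. We remove both restrictions. For every sufficiently large fixed $M$ we
obtain the drift, the piston's temperature and the heat flow almost surely as
$t\to\infty$, for the Newtonian dynamics with all its recollisions. For a
class of gases that includes the Maxwellian ones we also justify the second
term of the drift, of order $M^{-2}$, with an error $O(M^{-9/4+\delta})$. The
proofs use a Lyapunov function and a time reversal inequality.
\end{abstract}

\section{Introduction}
\label{secI}

Let a long tube be divided by a heavy movable wall, the piston, and let each
part contain an ideal gas. When the two pressures agree, no macroscopic force
acts on the piston, whatever the temperatures are. Nevertheless, Gruber,
Piasecki and Frachebourg \cite{GP,GF} found that the piston moves slowly
toward the hotter gas and conducts heat; see also \cite{IS}. They used a
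linear Boltzmann equation, in which every atom meets the piston only once.
Our aim is to prove their formulas for the mechanical system, in which slow
atoms hit the piston repeatedly and at arbitrarily distant times.

We work on the line, and set the mass of an atom and Boltzmann's constant
equal to one. The piston has mass $M$, position $X(t)$ and velocity $V(t)$.
Put
$$
 \eps=1/M,\qquad \alpha=2/(M+1),\qquad \nu=M\alpha=2-\alpha .
$$
The atoms do not interact with each other. A collision of the piston with an
atom of velocity $v$ produces the velocities
\begin{equation}
 V'=V+\alpha(v-V),\qquad v'=v-\nu(v-V). \label{coll}
\end{equation}
Initially $X(0)=0$, and $V(0)$ is any number with $|V(0)|\le\sqrt\eps$. The
atoms form a Poisson process in the $(x,v)$-plane with density $p_-(v)$ for
$x<0$ and $p_+(v)$ for $x>0$. Following \cite{C}, we write
$$
 F_n^-=\int_0^\infty v^np_-\,dv,\qquad F_n^+=\int_{-\infty}^0v^np_+\,dv,
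 \qquad Q_n=F_n^--F_n^+ .
$$
Our standing assumption is the following.

\medskip\noindent
{\bf (A)} The densities are even, $p_\pm(v)\le Ce^{-c|v|}$, and the pressures
$2F_2^\pm$ have a common value $P>0$. Thus $Q_2=0$.
\medskip

For a homogeneous gas and times of order $M$, the piston is described by an
Ornstein--Uhlenbeck process \cite{H,DGL}. Sz\'asz and T\'oth \cite{ST}
obtained a Wiener limit in thermal equilibrium for $M\ll t\ll M^{2-\delta}$.
Related limits for a tagged particle in a free gas remain under study
\cite{BL}, again on time scales tied to the large parameter. The drift
exceeds the diffusion only when $t\gg M^2$, and the only rigorous result on
it that we know for $M\gg1$ is the following. Put
\begin{equation}
 \theta=\frac{Q_3}{2Q_1},\qquad \gamma_1=\frac{Q_0Q_3}{4Q_1^2},\qquad
 \chi=4F_1^-\theta-2F_3^- . \label{first}
\end{equation}

\begin{theorem}[Chernov \cite{C}]
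Assume {\rm (A)}, and let $p_\pm$ vanish near zero and near infinity. There is
a Markov process with stationary mean $\gamma_1\eps+O(\eps^2)$ and mean square
$\theta\eps+O(\eps^2)$ which, for any fixed $A$, coincides with $V(t)$ on
$[0,M^A]$ with probability tending to one as $M\to\infty$.
\end{theorem}

The cutoff excludes Maxwellian gases, and the time bound excludes the limit
$t\to\infty$ for a given piston. Both extensions are left open in \cite{C}.
The expectation that slow atoms are harmless is also expressed in \cite{CLS}.

Besides $X(t)$ we consider
$$
 \Theta(t)=\int_0^t\min\{V^2(s),1\}\,ds,\qquad H(t)=\Delta E_-(t)+PX(t),
$$
where $\Delta E_-(t)$ is the kinetic energy gained by the left gas. Thus
$H(t)$ is the heat received by that gas. Below, $\delta>0$ is arbitrary and
$\eps<\eps_0$, where $\eps_0$ and $C$ depend only on $p_\pm$ and $\delta$.

\begin{theorem}
\label{tm1}
Assume {\rm (A)}. Then almost surely
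\begin{gather*}
 \limsup_{t\to\infty}\Big|\frac{X(t)}t-\gamma_1\eps\Big|\le C\eps^{3/2-\delta},\\
 \limsup_{t\to\infty}\Big|\frac{\Theta(t)}t-\theta\eps\Big|\le C\eps^{2-\delta},
 \qquad
 \limsup_{t\to\infty}\Big|\frac{H(t)}t-\chi\eps\Big|\le C\eps^{2-\delta}.
\end{gather*}
\end{theorem}

In particular, if the spatial densities differ, the piston almost surely
goes to infinity at linear speed in the direction of the rarer gas.

The exponent $3/2$ reflects the total momentum exchanged in recollisions. To
go further one has to find a cancellation, and for that we need one of two
additional conditions.

\medskip\noindent
{\bf (B0)} $p_\pm(v)=O(v^2)$ as $v\to0$, and $p_\pm(0)=0$.

\noindent
{\bf (B1)} $p_\pm$ have bounded variation, $p_\pm(0)>0$, and
$p_\pm(v)=p_\pm(0)+O(v^2)$ as $v\to0$.
\medskip

The gases of \cite{C} satisfy (B0), and Maxwellian gases satisfy (B1). Put
$p_0=p_-(0)+p_+(0)$ and
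\begin{equation}
 \omega=5\gamma_1\theta+\frac{2Q_4}{3Q_1},\qquad
 \theta_2=\frac\theta2+\frac{Q_0\omega-p_0\theta^2}{2Q_1},\qquad
 \gamma_2=\frac{3Q_0\theta_2-p_0\omega}{6Q_1}. \label{second}
\end{equation}

\begin{theorem}
\label{tm2}
Assume {\rm (A)} and {\rm (B1)}. Then almost surely
\begin{gather*}
 \limsup_{t\to\infty}\Big|\frac{X(t)}t-\gamma_1\eps-\gamma_2\eps^2\Big|
 \le C\eps^{9/4-\delta},\\
 \limsup_{t\to\infty}\Big|\frac{\Theta(t)}t-\theta\eps-\theta_2\eps^2\Big|
 \le C\eps^{9/4-\delta},\qquad
 \limsup_{t\to\infty}\Big|\frac{H(t)}t-\chi\eps\Big|\le C\eps^2 .
\end{gather*}
Under {\rm (A)} and {\rm (B0)} the same holds with $5/2$ in place of $9/4$.
\end{theorem}

Both theorems have finite time versions, which we prove along with them. For
every $t\ge1$ one may replace each $\limsup$ by the expectation at time $t$,
adding $C(t^{-1/2}+M^{1/2+\delta}t^{-1})$ to the right hand side. We also
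describe the fluctuations.

\begin{theorem}
\label{tm3}
Assume {\rm (A)} and either {\rm (B0)} or {\rm (B1)}. Let $M\to\infty$ and
$M^{1+\delta}\le t\le M^{9/2-\delta}$. Then the finite-dimensional
distributions of
$$
 s\mapsto t^{-1/2}\big[X(st)-(\gamma_1\eps+\gamma_2\eps^2)st\big]
$$
converge to those of a Wiener process with variance $D=Q_3/(4Q_1^2)$ per unit
time.
\end{theorem}

These times go far beyond the range in \cite{ST}, even in equilibrium,
although we do not prove tightness.

The coefficients (\ref{first}) and (\ref{second}) are those of the Boltzmann
theory \cite{GP,GF}, and we obtain them from moment equations as in
\cite{GF,C}. What is new is the control of recollisions for all times. In
Section~\ref{secMA} we reduce the theorems to two propositions, and in
Section~\ref{secTA} we treat heat flow and Maxwellian gases. The propositions
are proved in Sections~\ref{secLV} and \ref{secSA}. The second of these
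proofs compares the true motion with an auxiliary reversed process, an idea
taken from fluctuation theorems for partial entropy production \cite{SS}. The
use of conservation laws to bypass recollisions goes back to the equilibrium
work \cite{ST0}.

\section{Markov approximation and its error}
\label{secMA}

Constants $C,c>0$ may change from line to line but never depend on $\eps$ or
$t$. We write $[x]_+=\max\{x,0\}$. A collision is described by its side $\pm$
and the incoming velocities $(v,V)$, and we put $\mu=\max\{|v|,|V|\}$. By
(\ref{coll}),
\begin{equation}
 M(V'-V)=v-v',\qquad M(V'^2-V^2)=v^2-v'^2,\qquad v'-V'=V-v. \label{cons}
\end{equation}
Also $|V'|\le\mu$, $|v'|\le3\mu$ and $|v-V|\le|v-v'|\le2|v-V|$. On the left
we have $v'<V<V'<v$, so {\em the velocity of a left atom can only decrease}.
On the right the inequalities are reversed.

The fluxes are $k_-(v,V)=[v-V]_+$ and $k_+(v,V)=[V-v]_+$. When the index
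$\pm$ is omitted, an integral over the atom's velocity includes a sum over
both sides. For a function $f$ of a collision, let
$$
 \bar f(V)=\int f(v,V)\,p(v)\,k(v,V)\,dv .
$$
This is the rate at which $f$ accumulates in the Markov approximation.

In the true motion, some atoms are missing from the incoming flux because
they have already been hit. Put $y_v(s)=X(s)-vs$ and define the {\em shadows}
$$
 Y_v^-(s)=y_v(s)-\min_{[0,s]}y_v,\qquad Y_v^+(s)=\max_{[0,s]}y_v-y_v(s).
$$
An atom that starts at $(x,v)$ first meets the piston when $y_v$ first
reaches $x$, and this can happen only when $Y_v=0$. For almost every $s$,
\begin{equation}
 \dot Y_v^-=(V-v)\one\{Y_v^->0\},\qquad \dot Y_v^+=(v-V)\one\{Y_v^+>0\},
 \label{Ydot}
\end{equation}
and $V\le v$ if $Y_v^-=0$. Note that $Y_v^-$ is nonincreasing in $v$.

The {\em history} on $[0,t]$ consists of $V(0)$ and the initial data
$(x_i,v_i)$ of the atoms that hit the piston by time $t$, listed in the order
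of their first collisions. Let $V_i$ be the piston's velocity just before the
first collision of the $i$th atom. For $q_\pm(v,V)\ge0$ with $\int qk\,dv$
locally bounded in $V$, put
$$
 \Phi_q=\prod_iq(v_i,V_i)\,
 \exp\Big(-\int_0^t\!\!\int q(v,V(s))\,k(v,V(s))\one\{Y_v(s)=0\}\,dv\,ds\Big).
$$

\begin{lemma}
\label{lmH}
Almost surely the motion is defined for all times, with finitely many
collisions in every bounded interval. The history has density $\Phi_p$ with
respect to $\prod dx_i\,dv_i$. The first collisions form a marked point
process with conditional intensity $p(v)k(v,V(s))\one\{Y_v(s)=0\}$. For any
$q$ and any $V(0)$, the integral of $\Phi_q$ over all histories is at most
one.
\end{lemma}

\proof A system with finitely many atoms is a billiard in a polyhedral cone.
Outside a null set it has only simple collisions, finitely many in number
\cite{S}, and its flow preserves volume. By Galilean invariance the
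exceptional set is null for each fixed $V(0)$. So almost surely every finite
subconfiguration has a well defined motion.

Add the atoms one by one, each at the moment its free trajectory meets the
piston. Let $R$ be the largest initial speed among the piston and the atoms
added before time $t$. By the monotonicity above, $|V|\le R$ so far. If $R$
is the speed of an atom, that atom therefore started in $\{|x|\le2|v|t\}$.
This region contains finitely many atoms. Hence $R$ stays bounded, all added
atoms start in a bounded interval, and there are finitely many of them.

A given history occurs exactly when its atoms are present and no other free
trajectory meets the piston's path. The Poisson mass of such trajectories is
the integral in the exponent of $\Phi_p$. The multivariate Mecke formula
\cite{LP} now gives the density $\Phi_p$.

Finally, replace $x_i$ by the time $s_i$ of the first collision. This change
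of variables is injective and triangular, with
$|dx_i|=k(v_i,V_i)\one\{Y_{v_i}(s_i)=0\}\,ds_i$. It turns $\Phi_q$ into the
likelihood of the marked point process with intensity $qk\one\{Y_v=0\}$, on
the event that this process does not explode by time $t$. This proves the
remaining claims.\qed

Fix a small $\kappa\in(0,1/40)$ and put
$$
 a=\eps^{1/2-\kappa},\qquad \cC=\{s\le t:\ |V(s)|\le a\}.
$$
All sums over collisions refer to $[0,t]$. A {\em recollision} is any
collision of an atom other than its first. Define
\begin{gather*}
 \cN[f]=\sum_{\rm first}f-\int_0^t\!\!\int fpk\one\{Y_v=0\}\,dv\,ds,\\
 \cR[f]=\sum_{\rm rec}f,\qquad
 \cS[f]=\int_{\cC}\int fpk\one\{Y_v>0\}\,dv\,ds .
\end{gather*}
Then we have the identity
\begin{equation}
 \sum_{\rm all}f=\int_{\cC}\bar f(V)\,ds+\cN[f\one_{|V|\le a}]
 +\cR[f]-\cS[f]+\sum_{\rm first}f\one_{|V|>a}. \label{dec}
\end{equation}

For a process $A(t)$ we write $A\prec b$ if
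$$
 E|A(t)|\le Cbt\ \ \hbox{for all }t\ge1,\qquad\hbox{and}\qquad
 \limsup_{t\to\infty}|A(t)|/t\le Cb\ \ \hbox{a.s.}
$$
We write $A=O_*(b)$ if the same holds with the first bound weakened to
$E|A(t)|\le C(bt+a\sqrt t+Ma)$. We call $A$ {\em negligible} if, for every
$N$, we have $A\prec\eps^N$ for small $\eps$. Multiplication by a power of
$M$ preserves negligibility.

\begin{proposition}
\label{prL}
Assume {\rm (A)}. If $f$ has polynomial growth, then $\cN[f]$ is a square
integrable martingale and $\cN[f]/t\to0$ almost surely. Moreover, for $j\ge0$
and $b$ any fixed positive multiple of $a$, the following are negligible:
\begin{itemize}
\item[\rm(a)] $\int_0^t\one_{|V|>b}\,ds$, \ $\int_0^tV\one_{|V|>b}\,ds$, \ and
 $|V(t)|^j\one_{|V(t)|>b}$;
\item[\rm(b)] $\sum_{\rm first}(1+\mu)^j\one\{\max(|V|,|V'|)>b\}$ and its
 compensator;
\item[\rm(c)] $\cR[\,|v-v'|(1+\mu)^j\one_{\mu>b}]$;
\item[\rm(d)] $\cS[(1+\mu)^j\one_{\mu>b}]$.
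\end{itemize}
\end{proposition}

\begin{proposition}
\label{prS}
Assume {\rm (A)} and {\rm (B1)}. Let $\phi_\pm$ be fixed polynomials, and let
$g=\phi_\pm(v')-\phi_\pm(v)$ according to the side of the collision. Then
$$
 \cR[g]-\cS[g]=O_*(\eps^{9/4-10\kappa}).
$$
\end{proposition}

The first proposition already gives a bound on $\cR$ and $\cS$ separately.

\begin{lemma}
\label{lmC}
Assume {\rm (A)}. If $|f|\le C|v-v'|\mu^{j-1}$ with $j\ge1$, then
$\cR[|f|]+\cS[|f|]\prec a^{j+2}$. Under {\rm (B0)} the bound is $a^{j+4}$.
\end{lemma}

\proof By Proposition~\ref{prL}(c,d) we may restrict to $\mu\le a$. The bound
on $\cS$ is then immediate. Since the velocity of a left atom is monotone,
the sum of $|v-v'|$ over its recollisions with $\mu\le a$ is at most $4a$.
Such recollisions can occur only if it left its first collision with
$v'\ge-a$. That first collision has either $|V|>a$, which is negligible by
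Proposition~\ref{prL}(b), or $|V|\le a$ and $|v|\le5a$. Collisions of the
latter kind have intensity at most $Ca^2$, or $Ca^4$ under (B0). The right
side is symmetric.\qed

We now derive the moment equations. Put $m_j=\int_{\cC}V^j\,ds$. By
Proposition~\ref{prL}(a), $X(t)-m_1$ and $\Theta(t)-m_2$ are negligible. Let
$S_n(V)=\int(v-V)^{n-1}pk\,dv$, that is,
$$
 S_n(V)=\int_V^\infty(v-V)^np_-\,dv-\int_{-\infty}^V(v-V)^np_+\,dv .
$$
Then $S_n(0)=Q_n$, $S_n'=-nS_{n-1}$ and $S_0'=-p_--p_+$. Under (B0) or (B1)
this gives
\begin{equation}
\begin{aligned}
 S_1&=Q_1-Q_0V+\tfrac12p_0V^2+O(V^4),\\
 S_2&=-2Q_1V+Q_0V^2-\tfrac13p_0V^3+O(|V|^5),\\
 S_3&=Q_3+3Q_1V^2+O(|V|^3),\\
 S_4&=Q_4-4Q_3V+O(V^2).
\end{aligned} \label{Sexp}
\end{equation}
Under (A) alone, the terms containing $p_0$ become remainders of the same
order.

We apply (\ref{dec}) to $f_j=M(V'^j-V^j)$ for $j=1,\dots,4$. Here
$$
 \bar f_j=\nu\sum_{l=1}^j\binom jl\alpha^{l-1}V^{j-l}S_{l+1}(V).
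$$
The left side of (\ref{dec}) equals $M(V(t)^j-V(0)^j)$, which is at most
$CMa$ plus a negligible quantity. The last sum in (\ref{dec}) is negligible.
For $j\ge2$ the martingale has variance at most $Ca^2t$, so it is $O_*(a^5)$.
For $j=1$ it equals $\nu\cM$, where
$$
 \cM=\cN[(v-V)\one_{|V|\le a}],\qquad E\cM^2\le Ct .
$$
Lemma~\ref{lmC} applies to every $f_j$. By (\ref{cons}),
Proposition~\ref{prS} applies to $f_1=v-v'$ and $f_2=v^2-v'^2$. We obtain
\begin{align}
 2Q_1m_1&=Q_0m_2-\tfrac13p_0m_3+\cM+O_*(b_1),\label{m1}\\
 4Q_1m_2&=\alpha Q_3t+3\alpha Q_1m_2+2Q_0m_3-\tfrac23p_0m_4+O_*(b_2),\label{m2}\\
 6Q_1m_3&=3Q_0m_4+3\alpha Q_3m_1+\alpha^2Q_4t+O_*(a^5),\label{m3}\\
 8Q_1m_4&=6\alpha Q_3m_2+O_*(a^5).\label{m4}
\end{align}
Under (A) alone, $b_1=a^3$, $b_2=a^4$, and the terms with $p_0$ are omitted.
Under (B1), $b_1=b_2=\eps^{9/4-10\kappa}$. Under (B0), $b_1=b_2=a^5$.

Since $|m_j|\le a^jt$ and $\alpha=2\eps-2\eps^2+O(\eps^3)$, equations
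(\ref{m2}) and (\ref{m1}) give
\begin{equation}
 m_2=\theta\eps t+O_*(a^3),\qquad
 m_1=\gamma_1\eps t+\frac{\cM}{2Q_1}+O_*(a^3). \label{sol1}
\end{equation}
Then (\ref{m4}) and (\ref{m3}) give
\begin{equation}
 m_4=3\theta^2\eps^2t+O_*(a^5),\qquad m_3=\omega\eps^2t+O_*(a^5). \label{sol2}
\end{equation}
Returning to (\ref{m2}), we find $m_2=\theta\eps t+O_*(a^4)$ under (A) alone.
Under (B0) or (B1) we find
\begin{equation}
\begin{aligned}
 m_2&=(\theta\eps+\theta_2\eps^2)t+O_*(b_1),\\
 m_1&=(\gamma_1\eps+\gamma_2\eps^2)t+\frac{\cM}{2Q_1}+O_*(b_1).
\end{aligned} \label{sol3}
\end{equation}
Taking $\kappa<\delta/20$ proves the claims about $X$ and $\Theta$ in
Theorems~\ref{tm1} and \ref{tm2}, together with their finite time versions.

For Theorem~\ref{tm3}, the last error in (\ref{sol3}), divided by $\sqrt t$,
has mean absolute value at most $C(b_1\sqrt t+a+Ma/\sqrt t)$. This tends to
zero in the stated range of $t$. The predictable quadratic variation of $\cM$
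is $\int_{\cC}S_3(V)\,ds-\cS[(v-V)^2]$, which differs from $Q_3t$ by a
quantity $\prec a$. The sum of the fourth powers of the jumps of $\cM$ has
mean $O(t)$, so the Lindeberg condition holds. The martingale central limit
theorem \cite{JS} completes the proof.

\section{Thermodynamical consequences}
\label{secTA}

We first compute the heat flow. Let $f=(v^2-v'^2)/2$ at left collisions and
$f=0$ at right collisions, so that $H(t)=PX(t)-\sum_{\rm all}f$. On the left,
$f=\nu V(v-V)+\frac12\nu\alpha(v-V)^2$. Hence, for $|V|\le a$,
$$
 \bar f(V)=(P+c_\eps)V-4F_1^-V^2+2\eps F_3^-+2F_0^-V^3+O(V^4+\eps^2),
$$
where $c_\eps=O(\eps)$ does not depend on $V$. We substitute this into
(\ref{dec}). The term $Pm_1$ cancels $PX(t)$ up to a negligible quantity. By
(\ref{sol1}) and (\ref{sol2}), each of $c_\eps m_1$, $m_3$ and $m_4$ is
$O_*(\eps^2)$, and so is the martingale. Therefore
$$
 H(t)=4F_1^-m_2-2\eps F_3^-t-(\cR[f]-\cS[f])+O_*(\eps^2).
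$$
Lemma~\ref{lmC} and Proposition~\ref{prS} now give
$H(t)=\chi\eps t+O_*(a^4)$ under (A), and $H(t)=\chi\eps t+O_*(\eps^2)$ under
(B0) or (B1). This completes the derivation of the theorems from the two
propositions.

Now let the gases be Maxwellian, with temperatures $T_\pm$ and spatial
densities $P/T_\pm$. Put $d=\sqrt{T_+}-\sqrt{T_-}$. Gaussian integration gives
$$
 \theta=\sqrt{T_-T_+},\qquad \gamma_1=\sqrt{\pi/8}\,d,\qquad
 \frac{Q_4}{Q_1}=-6\gamma_1\theta,\qquad
 \frac{p_0}{Q_1}=\frac{d^2+\theta}{\theta^2}.
$$
Thus $\omega=\gamma_1\theta$ and $\theta_2=(\pi/8-1/2)d^2$. These values
agree with the formal stationary density of \cite{GP}. By Theorem~\ref{tm2},
almost surely every limit point of $X(t)/t$ equals
\begin{equation}
 \sqrt{\frac\pi8}\;\frac dM\left[1-\frac1M\left(\frac16+
 \frac{16-3\pi}{24}\,\frac{d^2}{\sqrt{T_-T_+}}\right)\right]
 +O(M^{-9/4+\delta}). \label{maxw}
\end{equation}
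The second term always slows the drift. The piston's temperature, measured by
$M\Theta(t)/t$, is
$$
 \sqrt{T_-T_+}-\frac{4-\pi}8\,\frac{d^2}M+O(M^{-5/4+\delta}),
$$
and the heat flow from right to left is $\sqrt{8/\pi}\,Pd/M+O(M^{-2})$. The
leading terms are the formulas of \cite{GP,GF} that remained heuristic in
\cite{C}. The diffusion constant is
$$
 D=\sqrt{\frac\pi2}\;\frac{T_-T_+}{P(\sqrt{T_-}+\sqrt{T_+})}.
$$

\section{Justification of the approximation: large velocities}
\label{secLV}

Here we prove Proposition~\ref{prL}. Over an infinite time the piston
occasionally becomes fast. It then catches up with atoms it has already hit,
and it creates shadows that later deprive it of friction. We must show that
these two effects cannot sustain themselves.

\begin{lemma}
\label{lmG}
Let $G\ge0$ be convex, nondecreasing and continuously differentiable. At a
right collision $G(V')\le G(V)$. At a left collision
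$$
 M[G(V')-G(V)]\le2[G(v)-G(v')].
$$
\end{lemma}

\proof The first claim is clear. At a left collision the intervals
$[V,V']\subset[v',v]$ have the same midpoint, and $M(V'-V)=v-v'$. The average
of $G'$ over $[V,V']$ is at most its average over the upper half of $[v',v]$.
The latter is at most twice its average over $[v',v]$.\qed

We will also use the following observation. If $V'>0$ at a left collision,
then $|V|\le v$. Indeed, $V<v$ and $-(1-\alpha)V<\alpha v$.

\medskip\noindent{\em Step 1: a bound along each trajectory.}
Let $b$ be a fixed multiple of $a$, let $j\ge1$, and take
$G(u)=[u-b]_+^{j+1}$. Then $G(V(0))=0$. A left atom whose first collision has
$V'\le b$ never increases $G(V)$. Summing Lemma~\ref{lmG} over the collisions
of each of the other left atoms, we get
\begin{multline*}
 MG(V(t))+\sum_{\rm right}M[G(V)-G(V')]+\sum_{\rm left\ rec}[G(v)-G(v')]\\
 \le3\sum_{\rm left\ first}G(v)\one_{V'>b}.
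\end{multline*}
At a right collision with $\mu=V\ge4b$ we have $V'\ge V/2$, so its term is at
least $|v-v'|(\mu/4)^j$. At a left recollision with $\mu=v\ge4b$, the top
eighth of $[v',v]$ lies in $[v/2,v]$, so its term is at least
$\frac18|v-v'|(\mu/4)^j$. Now $\mu=\max\{v,-V\}$ on the left and
$\mu=\max\{V,-v\}$ on the right. Adding the mirror image of the inequality
therefore yields
\begin{equation}
 M[\,|V(t)|-b]_+^{j+1}+\sum\nolimits^*|v-v'|\mu^j\one_{\mu\ge4b}\le C\Psi_j(b),
 \label{path}
\end{equation}
where $\sum^*$ runs over all recollisions and the first collisions with
$|V|\ge|v|$, and
$$
 \Psi_j(b)=\sum_{\rm first}|v|^{j+1}\one\{|V|\le|v|,\ |V'|>b\}.
$$

The collisions in $\Psi_j$ have flux at most $2|v|$, so $E\Psi_j(b)\le Ct$.
First collisions with $|V|>1+2|v|$ have $|v-v'|\ge1$ and are controlled by
(\ref{path}). The remaining ones have flux at most $1+3|v|$. Hence
$E\sum_{\rm first}(1+\mu)^j\le Ct$ for every $j$. It follows that $\cN[f]$ is
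a martingale with $E\cN[f]^2\le Ct$ whenever $|f|\le C(1+\mu)^j$. Doob's
inequality on dyadic intervals gives $\cN[f]/t\to0$ almost surely. In
particular, a nonnegative sum of this kind over first collisions is
$\prec b'$ exactly when its compensator is, for any $b'>0$.

\medskip\noindent{\em Step 2: a Lyapunov function.}
Let $B$ be a fixed multiple of $a$. Now define $G$ by $G(0)=0$ and
$G'(u)=\min\{[u-B]_+/B,1\}$. Put
\begin{gather*}
 L_-(s)=MG(V(s))+2\sum G(v_i(s)),\\
 \Gamma_+(s)=\int_{-\infty}^{-B}|v|p_+Y_v^+(s)\,dv,\qquad
 J_+=\int_{-\infty}^{-B}|v|p_+\,dv,
\end{gather*}
where the sum runs over the left atoms that have already collided. Let $L_+$,
$\Gamma_-$, $J_-$ be the mirror images, and note that $c\le J_\pm\le C$. Our
Lyapunov function is
$$
 \Lambda=\frac{L_-+\nu\Gamma_+}{J_+}+\frac{L_++\nu\Gamma_-}{J_-},\qquad
 \Lambda\ge0,\quad\Lambda(0)=0 .
$$

By Lemma~\ref{lmG}, $L_-$ does not increase at recollisions. At a left first
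collision it increases by at most
$$
 \xi_-=2v\,G'([V]_++\alpha v)\one\{|V|\le v\}.
$$
To see this we may assume $V'>B$, and then $|V|\le v$. If $V\ge0$, use
$M[G(V')-G(V)]\le2(v-V)G'(V')$ and $G(v')\le G(V)\le VG'(V')$. If $V<0$, the
increase is $MG(V')\le M\alpha v\,G'(\alpha v)$. At a right first collision,
$L_-$ decreases by at least
$$
 \xi_+=\nu|v|\,G'(V-\alpha|v|)\one\{v<-B\},
$$
because $V'\le V-\alpha|v|$ whenever $\xi_+>0$.

By (\ref{Ydot}),
$$
 \nu\dot\Gamma_+\le\nu J_+[-V-B]_+
 -\int_{-\infty}^{-B}\nu|v|\,p_+k_+\one\{Y_v^+>0\}\,dv .
$$
Since $\xi_+\le\nu|v|$, the last integral makes up for all the right
collisions that are missing because of shadows. Moreover, $\xi_+=0$ when
$|V|\le B$. Thus $L_-+\nu\Gamma_+$ is bounded above by a martingale of the
form $\cN[f]$ plus the time integral of
\begin{equation}
 \int\xi_-p_-k_-\,dv-\int\xi_+p_+k_+\,dv+\nu J_+[-V-B]_+-\nu\Sigma_+,
 \label{drift}
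\end{equation}
where
$$
 \Sigma_+=\one_{|V|\le B}\int_{-\infty}^{-B}|v|p_+k_+\one\{Y_v^+>0\}\,dv .
$$

The function $G'$ has Lipschitz constant $1/B$ and is constant on
$[2B,\infty)$. If $V<B/2$, then $\xi_->0$ requires $v>B/(2\alpha)$.
Consequently, for every $N$ and uniformly in $V$,
\begin{align*}
 \int\xi_-p_-k_-\,dv&\le2F_2^-G'(V)+C\eps B^{-1}\one_{V\ge B/2}+O(\eps^N),\\
 \int\xi_+p_+k_+\,dv&\ge\nu G'(V)(VJ_++F_2^+-CB^3)-C\eps B^{-1}\one_{V\ge B}.
\end{align*}
In (\ref{drift}) the terms with $F_2^\pm$ cancel up to $O(\eps)G'(V)$,
because the pressures are equal. We divide (\ref{drift}) by $J_+$ and add its
mirror image. The main terms combine into
$$
 \nu\big([\,|V|-B]_+-|V|G'(|V|)\big)\le-\nu B\one_{|V|\ge2B}.
$$
Writing $\tau(b)=\int_0^t\one_{|V|>b}\,ds$, we arrive at
\begin{multline}
 \Lambda(t)+B\tau(2B)+\int_0^t(\Sigma_-+\Sigma_+)\,ds\\
 \le\cN[f]+C(B^3+\eps/B)\,\tau(B/3)+C\eps^Nt, \label{lyap}
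\end{multline}
with some $f$ of polynomial growth.

\medskip\noindent{\em Step 3: conclusion.}
We have $B^2+\eps/B^2\le C\eps^{2\kappa}$. By (\ref{lyap}), if
$\tau(B/3)\prec\eps^{2\kappa n}$, then $\tau(2B)\prec\eps^{2\kappa(n+1)}$.
Starting from $\tau\le t$, induction shows that $\tau(b)$ is negligible for
every fixed multiple $b$ of $a$. So the whole left side of (\ref{lyap}) is
negligible.

If $|V|\le b/2$ and $|V'|>b$, then $|v|>b/(4\alpha)$. Hence the compensator
of $\Psi_j(b)$ is at most $C\tau(b/2)+C\eps^Nt$, and $\Psi_j(b)$ is
negligible. Now (\ref{path}) gives (c), the last claim in (a), and the part
of (b) with $|V|>1+2|v|$. The rest of (b) has compensator at most
$C\tau(b/2)+C\eps^Nt$.

For $|V|\le B$ and $v>2B$ we have $vk_-\ge2B^2$. The bounds on $\Sigma_-$ and
$\tau(B)$ therefore show that
\begin{equation}
 \int_0^t\!\!\int_{2B}^\infty p_-(v)\one\{Y_v^->0\}\,dv\,ds \label{shad}
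\end{equation}
is negligible, and so is its mirror image. This gives (d), since polynomial
weights cost only a power of $M$ for $|v|\le M$, and the tail $|v|>M$ is
exponentially small.

It remains to bound $\int_0^tV\one_{|V|>b}\,ds$. Fix $u>0$ with
$\int_{u/2}^up_-\,dv>0$, and let $\mathcal T=\{s\le t:Y_u^-(s)>0\}$. Since
$Y_v^-\ge Y_u^-$ for $v\le u$, the measure $|\mathcal T|$ is at most a
constant times (\ref{shad}), and $Y_u^-(t)\le C\Lambda(t)$. By (\ref{Ydot}),
$\int_{\mathcal T}V\,ds=Y_u^-(t)+u|\mathcal T|$, while $V\le u$ almost
everywhere outside $\mathcal T$. Hence
$$
 \int_0^tV\one_{|V|>b}\,ds\le Y_u^-(t)+(u+b)|\mathcal T|+u\tau(b),
$$
and the right side is negligible. The lower bound is symmetric.
Proposition~\ref{prL} is proved.\qed

\section{Justification of the approximation: slow atoms}
\label{secSA}

Here we prove Proposition~\ref{prS}. The idea is that collisions preserve
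phase volume and $p_\pm$ are nearly constant near zero, so the slow atoms
that return should replace, on average, those that are missing. A systematic
imbalance would be visible in the final velocities of the slow atoms and
would cost entropy. We show that too little entropy is available.

By linearity and Proposition~\ref{prL}(c,d), we may replace the polynomials
by functions $\phi_\pm$ of which one is zero and the other is nondecreasing
and $1$-Lipschitz with $\phi(0)=0$. Put
$$
 \lambda=\pm\eps^{1/4},\qquad\beta=\eps^{5/2-10\kappa},
$$
so that $a^5+\lambda^2a^4\le2\beta$ and $a\le|\lambda|$.

In this section $(w,W)=(v',V')$ denotes the outgoing pair. It determines the
incoming pair $(v,V)$, and its flux is $k(W,w)$. For a positive function
$\rho$ put
$$
 q^0(w,W)=p(v)\rho(V)/\rho(W).
$$
We first choose $\rho$ to be almost stationary for the Boltzmann equation.
The next lemma is a local version, with a remainder estimate, of the formal
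expansion in \cite{GP}.

\begin{lemma}
\label{lmrho}
There is a function $\rho(V)=\exp(-MV^2/2\theta+\psi(V))$, where $|\psi|\le1$
and $\psi$ has Lipschitz constant at most $CMa^2$, such that for $|W|\le a$
\begin{equation}
 \int q^0(w,W)k(W,w)\,dw-\int p(v)k(v,W)\,dv=O(\beta). \label{stat}
\end{equation}
\end{lemma}

\proof Put $\eta=\sqrt\eps$, $\Pi_0(U)=e^{-U^2/2\theta}$, and
\begin{align*}
 \cA_0\Pi&=4Q_1(U\Pi+\theta\Pi')',\\
 \cA_1\Pi&=-2Q_0(U^2\Pi)'-\tfrac43Q_4\Pi''',\\
 \cA_2\Pi&=\big((\tfrac23p_0U^3-4Q_1U)\Pi\big)'
 +\big((6Q_1U^2-4Q_3)\Pi\big)''+\tfrac{16}3Q_3(U\Pi)'''+\tfrac23Q_5\Pi''''.
\end{align*}
The Hermite functions $\Pi_0^{(n)}$ are eigenfunctions of $\cA_0$ with
eigenvalues $-4Q_1n$. So $\cA_0$ is invertible on polynomial multiples of
$\Pi_0$ with zero integral. Since $\cA_1\Pi$ and $\cA_2\Pi$ are derivatives,
we can solve
$$
 \cA_0\Pi_1=-\cA_1\Pi_0,\qquad\cA_0\Pi_2=-\cA_1\Pi_1-\cA_2\Pi_0,
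$$
with $\Pi_1/\Pi_0$ and $\Pi_2/\Pi_0$ polynomials of degrees at most $3$ and
$6$. Let $\Pi=\Pi_0+\eta\Pi_1+\eta^2\Pi_2$. Put $\rho(V)=\Pi(V/\eta)$ for
$|V|\le2a$, and continue $\psi$ by constants outside this interval. The
bounds on $\psi$ follow from $|U|\le2\eps^{-\kappa}$. Together with
(\ref{cons}) they give
\begin{equation}
 |\psi(W)-\psi(V)|\le Ca^2|v-w|,\qquad
 \frac{\rho(V)}{\rho(W)}\le e^{Ca|v-w|}\ \ \hbox{if }|W|\le a. \label{ratio}
\end{equation}

Let $\alpha'=\alpha/(1-\alpha)=2\eps/(1-\eps)$. Then $V=W-\alpha'(v-W)$ and
$w=W-(1+\alpha')(v-W)$. Hence $\rho(W)$ times the left side of (\ref{stat})
equals
$$
 \int p(v)k(v,W)\big[(1+\alpha')^2\rho(W-\alpha'(v-W))-\rho(W)\big]\,dv .
$$
By (\ref{ratio}) and (A), the range $|v|>1/a$ contributes
$O(e^{-c/a})\rho(W)$. In the remaining range, $U=W/\eta$ is shifted by
$O(\eps^\kappa)$. On this scale $\Pi$ changes by a bounded factor and
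$|\Pi^{(l)}|\le C\eps^{-l\kappa}\Pi$. Taylor's formula gives
$$
 -S_1(W)\Pi+(1+\alpha')^2\sum_{l=0}^4\frac{(-\alpha'/\eta)^l}{l!}
 S_{l+1}(W)\Pi^{(l)}+O(a^5)\Pi .
$$
By (\ref{Sexp}) this equals
$\eps(\cA_0+\eta\cA_1+\eta^2\cA_2)\Pi+O(a^5)\Pi$. The terms of orders $\eps$,
$\eps\eta$ and $\eps\eta^2$ vanish by construction. The others are bounded by
$C\eps\eta^3(1+|U|)^{10}\Pi_0\le C\beta\Pi$.\qed

We next define the intensity of an auxiliary process that runs backward in
time. Let
$$
 r_\pm(w)=p_\pm(0)\exp\big(-w^2/2\theta+\lambda\phi_\pm(w)\big),
$$
and divide the collisions into three types:
$$
 q(w,W)=\begin{cases}
 r(w)&\hbox{if }|W|\le a,\ |w|\le2a\quad\hbox{(type I)},\\
 \max\{q^0(w,W),\,\eps^3e^{-|w-W|}\}&\hbox{if }|W|\le a,\ |w|>2a\quad\hbox{(type II)},\\
 Ke^{-|w-W|}&\hbox{if }|W|>a\quad\hbox{(type III)}.
 \end{cases}
$$
By (\ref{ratio}) and (A), $q^0\le Ce^{-c|v|}$ for $|W|\le a$. So we can choose
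$K$, independent of $\eps$, at least three times as large as all values of
$q$ of types I and II. Then
$$
 \eps^3e^{-|w-W|}\le q\le K,\qquad q\le Ce^{-c|w-W|}.
$$
By (\ref{cons}), every collision satisfies
\begin{equation}
 \log\frac{\rho(V')}{\rho(V)}=\log\frac{r(v)}{r(v')}+\lambda g+\psi(V')-\psi(V).
 \label{tele}
\end{equation}

Since $V(0)$ is not random, we also need a slightly enlarged intensity. Put
$\zeta=\eps^5$ and $q^*(w,W)=\sup_{|u|\le2\zeta}q(w+u,W+u)$. We claim that
\begin{equation}
 \int(q^*-q)\,k(W,w)\,dw\le C\eps^3\qquad\hbox{for }|W|\le a/2. \label{qstar}
\end{equation}
Indeed, type I and the $2\zeta$-neighborhood of $|w|=2a$ contribute
$O(\zeta)$. In type II the shift adds $u$ to $v$ and $V$ and leaves $w-W$
unchanged. The range $|v|>1/a$ is exponentially small. For $|v|\le1/a$ the
ratio $\rho(V)/\rho(W)$ is bounded and changes by a factor $1+O(\zeta M)$.
The oscillation of $p$ on $[v-2\zeta,v+2\zeta]$ has integral $O(\zeta)$,
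because $p$ has bounded variation. The total is $O(\zeta M/a^2)$, which
proves (\ref{qstar}).

Define the backward shadows $\tilde Y_v^\pm(s)$ like $Y_v^\pm(s)$, with
$[s,t]$ in place of $[0,s]$.

\begin{lemma}
\label{lmZ}
For every $t$ we have $Ee^{Z}\le1$, where
\begin{gather*}
 Z=\log\big(2\zeta\rho(V(t))\big)+\sum_{\rm last}\log q(v',V')
 -\sum_{\rm first}\log p(v)+I,\\
 I=\int_0^t\!\!\int\big[p(v)k(v,V)\one\{Y_v=0\}
 -q^*(v,V)k(V,v)\one\{\tilde Y_v=0\}\big]\,dv\,ds,
\end{gather*}
and ``last'' refers to the last collision of each atom in $[0,t]$.
\end{lemma}

\proof Add to all initial velocities an independent number $u$, uniform on
$[-\zeta,\zeta]$. Consider the space of histories with $V(0)$ as an
additional coordinate. On it the boosted history has Lebesgue density
$\Phi_p/2\zeta$, where $\Phi_p$ is evaluated before the boost.

Let $\iota$ map a history to the state of the piston and the same atoms at
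time $t$, with positions measured from the piston and all velocities
reversed. This is again a history. The map $\iota$ is an involution, and it
preserves Lebesgue measure by Liouville's theorem and translation invariance.
It interchanges first and last collisions, and forward and backward shadows.

Let $q^\sharp$ and $\rho^\sharp$ be the suprema of $q$ and $\rho$ over shifts
of size at most $\zeta$, and put $\hat q(v,V)=q^\sharp(-v,-V)$. We have
$\int\rho^\sharp\,dV=O(\sqrt\eps)\le1$. By Lemma~\ref{lmH}, the function
$\hat\Phi=\rho^\sharp(-V(0))\Phi_{\hat q}$ has integral at most one, and
hence so does $\hat\Phi\circ\iota$. Thus the ratio of $\hat\Phi\circ\iota$ to
the density of the boosted history has expectation at most one. This ratio is
at least $e^Z$, since
$$
 q(w,W)\le q^\sharp(w+u,W+u)\le q^*(w,W),\qquad\rho(V)\le\rho^\sharp(V+u).
 \eqno\Box
$$

It remains to bound $Z$ from below. We write $A\gtrsim A'$ if $A\ge A'-\Xi$
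for some $\Xi\ge0$ with $\Xi\prec\beta$. Put $h=\log(q/q^0)$. For an atom
with successive collisions $c_1,\dots,c_n$ put
$$
 \Delta=\log\frac{q(c_n)}{q(c_1)}
 +\sum_{l=2}^n\log\frac{\rho(V')}{\rho(V)}(c_l).
$$
The product of $\rho(V')/\rho(V)$ over all collisions telescopes, so
\begin{equation}
 Z=\log\big(2\zeta\rho(V(0))\big)+\sum_{\rm atoms}\Delta+\sum_{\rm first}h+I.
 \label{Zdec}
\end{equation}
The first term is at least $-C\log M$. We treat the other three in turn.

\medskip\noindent{\em Step 1: recollisions.} We claim that
\begin{equation}
 \sum_{\rm atoms}\Delta\gtrsim\lambda\cR[g]. \label{st1}
\end{equation}
Only atoms with $n\ge2$ matter. If $c_1$ and $c_n$ are both of type I, then
(\ref{tele}) telescopes and $\Delta=\sum_{l\ge2}(\lambda g+\psi(V')-\psi(V))$.
By (\ref{ratio}) and Lemma~\ref{lmC}, the total contribution of $\psi$ is
$\prec a^5$.

For the other atoms we use
$$
 \Big|\log\frac{\rho(V')}{\rho(V)}-\lambda g\Big|\le C|v-v'|(1+\mu).
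$$
Summed over all recollisions with $\mu>a/3$, this is negligible. Summed over
the recollisions of one atom with $\mu\le a/3$, it is at most $Ca\le1$. So it
suffices to show that the sum, over these atoms, of the positive part of
$$
 1+\log\frac{q(c_1)}{q(c_n)}
$$
is negligible. Each such term is at most $C\log M+|v-v'|(c_n)$. There are
four cases.

\begin{itemize}
\item $c_1$ is of type III. The number of these atoms is negligible by
Proposition~\ref{prL}(b). The quantity $|v-v'|(c_n)$ is either at most $4a$
or is covered by Proposition~\ref{prL}(c).
\item $c_1$ is not of type III but $c_n$ is. By the choice of $K$ the term is
at most $|v-v'|(c_n)$, and $\mu(c_n)>a$. Proposition~\ref{prL}(c) applies.
\item $c_n$ is of type II. Then $|v-v'|(c_n)>a$ and $\mu(c_n)>a/3$, so the
number of these atoms is at most $a^{-1}\cR[|v-v'|\one_{\mu>a/3}]$.
Proposition~\ref{prL}(c) applies again.
\item $c_1$ is of type II and $c_n$ is of type I. This cannot happen. A left
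atom leaves a collision of type II with velocity below $-2a$, and its
velocity never increases. The right side is symmetric.
\end{itemize}
This proves (\ref{st1}).

\medskip\noindent{\em Step 2: first collisions.} Put $\ell=\log(r/p)$. By
(B1), $\ell(v)=O(|\lambda|a)$ for $|v|\le5a$. In type II we have $h\ge0$. In
type III we have $h\ge-C(1+\mu)^2$, which gives a negligible sum. In type I
we have $|v|\le5a$, and (\ref{tele}) gives
\begin{equation}
 h=\ell(v)+\lambda g+O(a^3). \label{hI}
\end{equation}
Define
$$
 h_0=(\ell(v)+\lambda g)\one\{|V|\le a,\ |v'|\le2a\}.
$$
This indicator differs from that of type I only when $\max(|V|,|V'|)>a$. The
number of first collisions with $|V|\le a$ and $|v|\le5a$ is $\prec a^2$.
Hence
$$
 \sum_{\rm first}h\gtrsim\sum_{\rm first}h_0
 =\cN[h_0]+\int_{\cC}\bar h_0(V)\,ds-\cS[h_0].
$$
For $\mu\le a/3$ we have $h_0=\ell\one_{|v|\le2a}+\lambda g$. By
Proposition~\ref{prL}(d), therefore,
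\begin{equation}
 \sum_{\rm first}h\gtrsim\cN[h_0]+\int_{\cC}\bar h_0(V)\,ds
 -\cS[\ell\one_{|v|\le2a}]-\lambda\cS[g]. \label{st2}
\end{equation}

\medskip\noindent{\em Step 3: the compensators.} Outside $\cC$ the inner
integral in $I$ is bounded below by a constant. Using this, (\ref{qstar}) and
Proposition~\ref{prL}(a), we get
\begin{multline}
 I\gtrsim\int_{\cC}\int\big[p(v)k(v,V)-q(v,V)k(V,v)\big]\,dv\,ds-\cS[1]\\
 +\int_{\cC}\int_{|v|\le2a}r(v)k(V,v)\one\{\tilde Y_v>0\}\,dv\,ds. \label{I1}
\end{multline}

The forward and backward shadows are related by an exact identity. For each
side and each $v$,
\begin{multline}
 \int_0^tk(v,V)\one\{Y_v=0\}\,ds-\int_0^tk(V,v)\one\{\tilde Y_v=0\}\,ds\\
 =\int_0^t[k(v,V)-k(V,v)]\,ds. \label{ident}
\end{multline}
Indeed, for the left side the three integrals equal $y_v(0)-\min y_v$,
$y_v(t)-\min y_v$ and $y_v(0)-y_v(t)$, with the minimum taken over $[0,t]$.
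The right side is symmetric. Writing $\cC'=[0,t]\setminus\cC$, we deduce
\begin{multline*}
 \int_{\cC}k(V,v)\one\{\tilde Y_v>0\}\,ds\ge\int_{\cC}k(v,V)\one\{Y_v>0\}\,ds\\
 -\int_{\cC'}k(v,V)\one\{Y_v=0\}\,ds-\Big|\int_{\cC'}(v-V)\,ds\Big|.
\end{multline*}
Multiply by $r(v)$ and integrate over $|v|\le2a$, where $r=pe^\ell\le2p$. The
last two terms become negligible by Proposition~\ref{prL}(b) and (a). Also
$\cS[\one_{|v|>2a}]$ is negligible. So the last two terms of (\ref{I1})
together are
\begin{equation}
 \gtrsim\cS[(e^\ell-1)\one_{|v|\le2a}]\ge\cS[\ell\one_{|v|\le2a}]. \label{I2}
\end{equation}

For the first term of (\ref{I1}), fix $|W|\le a$. By Lemma~\ref{lmrho} and
the definition of $q$,
\begin{multline*}
 \int q(w,W)k(W,w)\,dw-\int p(v)k(v,W)\,dv\\
 \le C\beta+\int_{|w|\le2a}(e^h-1)\,q^0\,k(W,w)\,dw .
\end{multline*}
We compare the last integral with $\bar h_0(W)$ by changing the variable from
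$w$ to $v$. The measure $q^0k(W,w)\,dw$ becomes
$(1+O(a^2))\,p(v)k(v,W)\,dv$, and its mass on $|w|\le2a$ is $O(a^2)$. The
velocity $w$ differs by $O(\eps a)$ from the outgoing velocity for the
incoming pair $(v,W)$. So the two domains of integration differ by intervals
of length $O(\eps a)$. On their common part, (\ref{hI}) gives
$$
 e^h-1=h_0(v,W)+O(a^3+\lambda^2a^2).
$$
Both integrands are $O(|\lambda|a)$. Hence the integral equals
$\bar h_0(W)+O(a^5+\lambda^2a^4)$. Together with (\ref{I2}) this yields
\begin{equation}
 I\gtrsim-\int_{\cC}\bar h_0(V)\,ds+\cS[\ell\one_{|v|\le2a}]. \label{st3}
\end{equation}

\medskip\noindent{\em Step 4: conclusion.} We insert (\ref{st1}), (\ref{st2})
and (\ref{st3}) into (\ref{Zdec}). The terms with $\bar h_0$ and $\ell$
cancel, and we obtain
\begin{equation}
 \lambda(\cR[g]-\cS[g])\le[Z]_++|\cN[h_0]|+C\log M+\Xi,\qquad\Xi\prec\beta .
 \label{final}
\end{equation}
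Here $E[Z]_+\le1$ by Lemma~\ref{lmZ}, and $E|\cN[h_0]|\le C|\lambda|a^2\sqrt t$.
Using both signs of $\lambda$, we get
$$
 E|\cR[g]-\cS[g]|\le C\big(\eps^{9/4-10\kappa}t+a^2\sqrt t
 +\eps^{-1/4}\log M\big),
$$
which is the required bound in the mean.

By Lemma~\ref{lmZ} and the Borel--Cantelli lemma, almost surely
$Z\le2\log t$ for all large integers $t$. So (\ref{final}) gives the almost
sure bound along the integers. By our choice of $\phi_\pm$, the process
$\cR[g]$ is monotone in $t$, while $\cS[g]$ is Lipschitz in $t$. The bound
therefore holds along all real $t$. Proposition~\ref{prS} is proved, and with
it Theorems~\ref{tm1}--\ref{tm3}.\qed

We close with the limits of these results. We have not shown that $X(t)/t$
converges at fixed $M$, only that all its limit points lie in an interval of
length $O(M^{-9/4+\delta})$ under (B1). Our estimates concern time integrals,
and not the expectation of $V(t)$ at a single instant. If one of $p_\pm(0)$
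vanishes and the other does not, only Theorem~\ref{tm1} applies.

Finally, we do not expect the exponent $9/4$ to be sharp. Apart from terms
quadratic in $\lambda$, the essential loss comes from the non-Gaussian
correction $\psi$, whose increments do not telescope along the collisions of
a single atom. A heuristic count of recollisions suggests that the true
deviation from the Boltzmann drift is of order at most $M^{-5/2}$. For
Maxwellian gases this remains open.

\begin{thebibliography}{DGL}

\bibitem[BL]{BL} T.~Bodineau and P.~Le Bris, Linear Landau equation as a limit
of a tagged particle in mean field interaction with a free gas,
arXiv:2602.16440.

\bibitem[C]{C} N.~Chernov, On a slow drift of a massive piston in an ideal gas
that remains at mechanical equilibrium, arXiv:cond-mat/0303395.

\bibitem[CLS]{CLS} N.~Chernov, J.~L.~Lebowitz and Ya.~Sinai, Dynamics of a
massive piston in an ideal gas, {\em Russian Math. Surveys} {\bf 57} (2002),
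1045--1125.

\bibitem[DGL]{DGL} D.~D\"urr, S.~Goldstein and J.~L.~Lebowitz, A mechanical
model of Brownian motion, {\em Comm. Math. Phys.} {\bf 78} (1981), 507--530.

\bibitem[GF]{GF} Ch.~Gruber and L.~Frachebourg, On the adiabatic properties of
a stochastic adiabatic wall: evolution, stationary non-equilibrium, and
equilibrium states, {\em Physica A} {\bf 272} (1999); arXiv:cond-mat/9904020.

\bibitem[GP]{GP} Ch.~Gruber and J.~Piasecki, Stationary motion of the
adiabatic piston, {\em Physica A} {\bf 268} (1999); arXiv:cond-mat/9812359.

\bibitem[H]{H} R.~Holley, The motion of a heavy particle in an infinite one
dimensional gas of hard spheres, {\em Z. Wahrsch. Verw. Gebiete} {\bf 17}
(1971), 181--219.

\bibitem[IS]{IS} M.~Itami and S.~Sasa, Nonequilibrium statistical mechanics
for adiabatic piston problem, arXiv:1405.1874.

\bibitem[JS]{JS} J.~Jacod and A.~N.~Shiryaev, {\em Limit Theorems for
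Stochastic Processes}, 2nd ed., Springer, 2003.

\bibitem[LP]{LP} G.~Last and M.~Penrose, {\em Lectures on the Poisson
Process}, Cambridge University Press, 2017.

\bibitem[SS]{SS} N.~Shiraishi and T.~Sagawa, Fluctuation theorem for
partially-masked nonequilibrium dynamics, arXiv:1403.4018.

\bibitem[S]{S} Ya.~G.~Sinai, Billiard trajectories in a polyhedral angle,
{\em Russian Math. Surveys} {\bf 33} (1978), no.~1, 219--220.

\bibitem[ST1]{ST0} D.~Sz\'asz and B.~T\'oth, Bounds for the limiting variance
of the ``heavy particle'' in $\mathbb R^1$, {\em Comm. Math. Phys.} {\bf 104}
(1986), 445--455.

\bibitem[ST2]{ST} D.~Sz\'asz and B.~T\'oth, Towards a unified dynamical theory
of the Brownian particle in an ideal gas, {\em Comm. Math. Phys.} {\bf 111}
(1987), 41--62.

\end{thebibliography}

\end{document}
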